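# Smooth Convex Optimization in Polynomial Time with Logarithmically Many Vectors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a convex function of $n$ variables with Hölder continuous Hessian can be minimized to accuracy $\varepsilon$ in time polynomial in $n$ and $L\approx\log(n\Lambda/\varepsilon)$, using $O(nL\log(nL))$ bits of memory. Here $\Lambda$ bounds the function and its derivatives. The algorithm is randomized and uses only function values. Like the ellipsoid method, it depends on the accuracy and the conditioning only through their logarithms. Its memory is that of gradient descent, up to one logarithmic factor. This answers a question of Woodworth and Srebro for smooth objectives and randomized algorithms. The proof shows that the Hessian, averaged over a suitable random parallelepiped of logarithmic dimension, is a good preconditioner in all $n$ directions. Only the center and the edges of the parallelepiped need to be stored.

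## 1 Introduction

### 1.1 Problem Statement

We consider the problem

$$\min_{x\in\mathbb R^n,\ \|x\|\le 1} f(x),$$

where $f$ is convex and is known through an oracle. Two families of methods are available. Gradient and inertial methods keep a few vectors, but their iteration count is a power of $1/\varepsilon$ or of the condition number. Ellipsoid and cutting-plane methods learn the geometry of $f$ and depend on these quantities only logarithmically, but they keep an $n\times n$ matrix.

Limited-memory quasi-Newton methods [17] and inertial dynamics with Hessian-driven damping [1, 3] try to adapt to the geometry without such a matrix. Castera, Attouch, Fadili and Ochs [9] proved that an inertial dynamics with variable mass, which can be written without the Hessian, stays close to the continuous Newton method. They proposed it as a step towards algorithms with the storage of first-order methods and the robustness to conditioning of second-order ones. Their guarantees hold in continuous time and do not tell whether such algorithms exist.

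Woodworth and Srebro [24, Question 2] posed the corresponding complexity problem. They asked whether nearly linear memory allows polynomially many oracle calls when $1/\varepsilon$ is superpolynomial in $n$. Both works lead to the same question:

> *must an algorithm store a matrix in order to overcome ill-conditioning?*

### 1.2 Main Contributions

We prove that it need not when $f$ has a Hölder continuous Hessian.

– We give a randomized algorithm that runs in time $(nL)^{O(1)}$ with $O(nL\log(nL))$ bits (Theorem 2.1). This count includes all workspace and every random bit that is used more than once.

– We show that a preconditioner can be encoded by logarithmically many vectors (Theorem 3.1). The Hessian of a convex function $F$ at one point may say nothing about its sublevel sets. Its mean under the density proportional to $e^{-F}$ does, but an average over independent points would require storing too many of them. We replace these points by the vertices of a parallelepiped, each of which has nearly this law.

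– We show that the encoding can be renewed as the sublevel sets shrink. Each new encoding is read without the previous ones, and its quality does not deteriorate.

**Table 1.** Informal comparison. The two cutting-plane rows need no smoothness.

| Method | Memory (bits) | Oracle calls |
|---|---|---|
| Gradient and inertial methods | $O(nL)$ | a power of $\Lambda/\varepsilon$ |
| Cutting planes [23, 7] | $O(n^2L)$ | $O(nL)$ |
| Recursive cutting planes [7], $1\le p\le n$ | $O(n^2L/p)$ | $O(nL/p)^p$ |
| Theorem 2.1 | $O(nL\log(nL))$ | $(nL)^{O(1)}$ |

The result has two limitations. The question in [24] is stated for deterministic algorithms and non-smooth functions, and we do not settle that version. Also, the degree of our polynomial is very large, so the algorithm is not practical.

### 1.3 Related work

Most results on memory in convex optimization are lower bounds. Marsden, Sharan, Sidford and Valiant [19] showed that the optimal number of queries requires superlinear memory, and this was strengthened in [6, 10]. Menart, Nikolov and Shamir [20] proved that randomized algorithms with $M$ bits need $\widetilde\Omega(n^2/\sqrt M)$ queries on Lipschitz convex functions. These bounds are polynomial in $n$. When only a separation oracle is available, Blanchard [5] and Yu and Blanchard [25] proved superpolynomial lower bounds for nearly linear memory. Theorem 2.1 therefore has no analogue for feasibility problems.

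The closest algorithms are the recursive cutting planes of Blanchard, Zhang and Jaillet [7] and the solvers of Liu, Nguyen and Yang [18]. The latter handle linear systems and linear programs in nearly linear space, and Lemma 2.5 below is a simple form of their modular approach. Such solvers can compute a Newton step in small memory. However, without additional structure such as self-concordance, the known global rates of regularized Newton methods are still powers of $1/\varepsilon$ or of a condition number [21].

We borrow several ideas. Passing from two independent samples to their sum and difference is the doubling trick used to prove Gaussian optimality [16, 13]. Its iteration is a localization scheme in the sense of [11]. Smoothing by random subspaces is a property of Radon transforms, related to the sampling theorem of Klartag and Regev [15]. Blanchard [5] observed that a random subspace of small dimension meets every facet of a cube, and identified this as an obstacle to lower bounds. We also use two-point sampling [12], the grid walk of [2], and optimization by sampling shrinking convex sets [4]. To our knowledge, Theorems 2.1 and 3.1 are new.

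### 1.4 Organization

Section 2 states the main result and the standard tools. Section 3 constructs the preconditioner, and Section 4 uses it to minimize $f$. Section 5 lists open problems. Three technical lemmas are proved in the appendices.

## 2 Setting and Main Result

We write $\mathsf B$ for the closed unit ball, $\|\cdot\|$ for the Euclidean and operator norms, and $\|\cdot\|_{\mathrm{HS}}$ for the Hilbert–Schmidt norm of a tensor. The letter $C$ denotes universal constants. An exponent $\alpha\in(0,1]$ is fixed, and constants in $O(\cdot)$ may depend on $\alpha$ only.

**Assumption 1.**

- The function $f$ is convex and twice continuously differentiable on the open ball of radius $2$. On this ball, a known integer $\Lambda\ge1$ bounds $|f|$, $\|\nabla f\|$ and $\|\nabla^2f\|$, and $\|\nabla^2f(x)-\nabla^2f(x')\|\le\Lambda\|x-x'\|^\alpha$.
- Given a dyadic point $x\in\mathsf B$ and an integer $b$, an oracle returns $f(x)$ with error at most $2^{-b}$. It always gives the same answer to the same query.

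For $\varepsilon\in(0,1)$ we set $L=\lceil\log_2(4n\Lambda/\varepsilon)\rceil$.

**Theorem 2.1.** *Under Assumption 1, a randomized algorithm returns, with probability at least $9/10$, a point $x\in\mathsf B$ such that $f(x)\le\min_{\mathsf B}f+\varepsilon$. On every run it uses $(nL)^{O(1)}$ bit operations and oracle calls, and $O(nL\log(nL))$ bits of memory. Each query has $O(L)$ bits per coordinate and precision $b=O(L)$.*

**Remark 2.2.** For $f(x)=\|x-x_0\|^2$ with $x_0$ uniform in $\mathsf B$, a given output is correct with probability at most $\varepsilon^{n/2}$. Hence $\Omega(n\log(1/\varepsilon))$ bits are needed to hold the answer, as in [24]. When $\varepsilon\le1/(n\Lambda)$, our memory bound is thus optimal up to the factor $\log(nL)$.

Applying the theorem with accuracy $\mu\varepsilon^2/2$ gives the dependence on the conditioning.

**Corollary 2.3.** *If $f$ is moreover $\mu$-strongly convex with $\mu\le1$, its minimizer on $\mathsf B$ can be located within distance $\varepsilon$ with the same guarantees, where now $L=\lceil\log_2(4n\Lambda/(\mu\varepsilon))\rceil$.*

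We now collect the tools. For a convex function $W$ with $e^{-W}$ integrable, $\pi_W$ denotes the probability measure with density proportional to $e^{-W}$. For a probability measure $\pi$, we write $v(\pi)$ for the trace of its covariance. We use two published facts.

**(F1)** If $\pi$ is log-concave, every Borel set $S$ has boundary measure at least $\min\{\pi(S),1-\pi(S)\}/(C\sqrt{v(\pi)})$. Consequently, $\operatorname{Var}_\pi h\le Cv(\pi)\int\|\nabla h\|^2\,d\pi$ for every Lipschitz function $h$ [14, 8].

**(F2)** If the uniform measure on a convex body $K$ has mean $0$ and covariance $I$, then $\mathsf B\subset K\subset(n+1)\mathsf B$ [14].

The next two lemmas are standard. We prove them in Appendices A and B in order to account for their memory.

**Lemma 2.4.** *Let $Q\ge1$ and $\delta\in(0,1)$. Let $W:\mathbb R^n\to\mathbb R$ be convex and $Q$-Lipschitz, with $W(w)\ge W(0)+\|w\|/Q-Q$ for all $w$. One can generate a random cube of a dyadic grid such that a uniform point of this cube has a law within $\delta$ of $\pi_W$ in total variation. The time is polynomial in $(n,Q,1/\delta)$ and the memory is $O(n\log(2nQ/\delta))$ bits. All points visited have polynomial norm, and values of $W$ are needed only up to an inverse polynomial error.*

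**Lemma 2.5.** *Let $A$ be a positive definite matrix whose entries are $b$-bit dyadic numbers, available on demand, with $b\ge\log_2(2n)$. There is a matrix $T$ with $T^\top AT=I$, each entry of which can be computed with error $2^{-b}$ in time $(nb)^{O(1)}$ and with $O(nb)$ bits.*

## 3 A Preconditioner Encoded by Few Vectors

In this section we work in coordinates where the function is well scaled. The algorithm will not know these coordinates.

**Assumption 2.** The function $F:\mathbb R^n\to\mathbb R$ is convex, $1$-Lipschitz and of class $C^3$, with bounded second and third derivatives. Moreover $e^{-F}$ is integrable, and $\int\|u\|^2\,d\pi_F(u)\le D^2$ for some $D\ge1$.

The bounds on the second and third derivatives do not enter any estimate of this section.

### 3.1 Construction

Fix $\delta\in(0,1)$ and a sufficiently large universal constant $C_1$. Set

$$\sigma=\frac{\delta}{5n},\qquad \lambda=\frac{\delta}{8D^2},\qquad k=\Big\lceil\log_2\frac{C_1}{\delta\lambda^3\sigma^4}\Big\rceil,\qquad M=n\Big(\frac{8e^3}{\delta\lambda\sigma}\Big)^2,\qquad N=\Big\lceil\frac{576M^2}{\delta\lambda^2}\Big\rceil. \tag{1}$$

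Both $2^k$ and $N$ are polynomial in $(n,D,1/\delta)$. The construction has three steps.

*Smoothing.* Let $Y$ be the $n\times5$ matrix with independent columns $Y_1,\dots,Y_5\sim\mathcal N(0,\sigma^2I)$, and define

$$G_0(u)=\int_{[0,1]^5}F(u+Yc)\,dc .$$

*Folding.* For $i=1,\dots,k$, draw $X$ and $X'$ independently from $\pi_{G_{i-1}}$, and set

$$y_i=\frac{X-X'}2,\qquad G_i(u)=G_{i-1}(u+y_i)+G_{i-1}(u-y_i). \tag{2}$$

Then draw $m\sim\pi_{G_k}$. For $s\in\{-1,1\}^k$, let $p_s=m+\sum_is_iy_i$.

*Quadrature.* Given $s$ and $\omega\in[0,1]^5$, put

$$q=p_s+\sum_{i=2}^5\omega_iY_i,\qquad \varphi(t)=t+\langle\nabla F(q+tY_1),Y_1\rangle .$$

By convexity $\varphi'\ge1$, so a unique $t_*\in[0,1]$ satisfies $\varphi(t_*)=(1-\omega_1)\varphi(0)+\omega_1\varphi(1)$. Define

$$R_s(\omega)=\frac{\varphi(1)-\varphi(0)}{\varphi'(t_*)}\,\nabla^2F(q+t_*Y_1). \tag{3}$$

This places the nodes where the curvature is, even if it is concentrated on a very thin set. Finally, draw $a$ and $a'$ independently and uniformly in $[0,1)^5$, let $\omega^{(j)}=a+ja' \bmod 1$, and set

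$$\widehat A=\frac1{2^kN}\sum_{j=1}^N\ \sum_{s\in\{-1,1\}^k}R_s(\omega^{(j)}). \tag{4}$$

**Theorem 3.1.** *Under Assumption 2, with probability at least $1-6\delta$,*

$$\frac\lambda2\,I\preceq\widehat A\preceq\frac1\delta\,I .$$

**Remark 3.2.** The matrix $\widehat A$ is determined by $F$, the $k+6$ vectors $Y_i,y_i,m$, and ten scalars. Only the law of $Y$ refers to the scalar product. Everything else commutes with affine changes of variables, under which $\widehat A$ transforms as a quadratic form. Once the vectors are stored, (4) can therefore be evaluated in any coordinates.

### 3.2 Analysis

The proof compares two scales. After folding, the mean of $2^{-k}\nabla^2G_k$ under $\pi_{G_k}$ is bounded below, although this measure lives at scale $2^{-k/2}$. After smoothing, the Hessian hardly varies at that scale. The next two lemmas provide these facts.

**Lemma 3.3.** *Conditionally on $Y$, each $p_s$ has law $\pi_{G_0}$, and $\mathbb E[v(\pi_{G_k})\mid Y]\le2^{-k}v(\pi_{G_0})$.*

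*Proof.* Condition on $Y,y_1,\dots,y_{i-1}$, and let $m_i=(X+X')/2$ in (2). The pair $(m_i,y_i)$ has density proportional to $\exp(-G_{i-1}(m_i+y_i)-G_{i-1}(m_i-y_i))$. Hence the conditional law of $m_i$ given $y_i$ is $\pi_{G_i}$.

It follows that adding $y_i$ or $-y_i$ to a sample of $\pi_{G_i}$ gives, after averaging over $y_i$, a sample of $\pi_{G_{i-1}}$. Applying this for $i=k,\dots,1$ proves the first claim. By the law of total variance, the mean of $v(\pi_{G_i})$ over $y_i$ is at most $\operatorname{tr}\operatorname{Cov}(m_i)=v(\pi_{G_{i-1}})/2$. This proves the second. ∎

**Lemma 3.4.** *We have $\mathbb E\int\|\nabla^3G_0\|_{\mathrm{HS}}^2\,d\pi_F\le C\sigma^{-4}$.*

*Proof.* Fix $x\in\mathbb R^n$ and distinct $c,c'\in[0,1]^5$. Let $Z\sim\mathcal N(0,I)$ be independent of $Y$. With $r=1+\|c\|^2$ and $r'=1+\|c'\|^2$, write

$$\sigma Z+Yc=\sigma\sqrt r\,U,\qquad \sigma Z+Yc'=\sigma\sqrt{r'}\,U' .$$

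Then $U$ and $U'$ are jointly Gaussian standard vectors with cross-covariance $\rho I$, where $\rho=(1+\langle c,c'\rangle)/\sqrt{rr'}>0$. The Cauchy–Schwarz inequality gives $rr'(1-\rho^2)\ge\|c-c'\|^2$, so

$$1-\rho\ge\frac{\|c-c'\|^2}{2rr'}. \tag{5}$$

The maps $h(u)=\nabla F(x+\sigma\sqrt r\,u)$ and $\tilde h(u)=\nabla F(x+\sigma\sqrt{r'}\,u)$ are bounded by $1$ in norm. Let $h_j$ and $\tilde h_j$ be their Hermite components of degree $j$. Then

$$\mathbb E\langle\nabla^2h(U),\nabla^2\tilde h(U')\rangle=\sum_{j\ge2}j(j-1)\rho^{j-2}\langle h_j,\tilde h_j\rangle_{L^2}\le\frac2{(1-\rho)^2}.$$

Here we used $\sum_j\|h_j\|_{L^2}\|\tilde h_j\|_{L^2}\le1$ and $\frac12j(j-1)\rho^{j-2}\le\sum_{i\ge0}(i+1)\rho^i=(1-\rho)^{-2}$. By the chain rule, (5) and $r,r'\le6$,

$$\mathbb E\big\langle\nabla^3F(x+\sigma Z+Yc),\nabla^3F(x+\sigma Z+Yc')\big\rangle\le\frac{2}{\sigma^4rr'(1-\rho)^2}\le\frac{288}{\sigma^4\|c-c'\|^4}.$$

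The right-hand side is integrable in $(c,c')$ because $c$ has five coordinates. Thus $\mathbb E\|\nabla^3G_0(x+\sigma Z)\|_{\mathrm{HS}}^2\le C\sigma^{-4}$ for every $x$.

Now draw $x\sim\pi_F$ independently. Since $F$ is $1$-Lipschitz, Jensen's inequality gives $\mathbb E\,e^{-F(u-\sigma Z)}\ge e^{-F(u)-\sigma\sqrt n}\ge e^{-F(u)-1}$. The law of $x+\sigma Z$ therefore dominates $e^{-1}\pi_F$, and the result follows. ∎

*Proof of Theorem 3.1.* We begin with a general observation. Let $W$ be convex and Lipschitz, with bounded continuous Hessian and $e^{-W}$ integrable, and let $\bar u$ be the mean of $\pi_W$. For a unit vector $w$, integration by parts gives

$$\int\langle\nabla^2W\,w,w\rangle\,d\pi_W=\int\langle\nabla W,w\rangle^2\,d\pi_W,\qquad \int\langle\nabla W,w\rangle\langle u-\bar u,w\rangle\,d\pi_W=1 .$$

The Cauchy–Schwarz inequality then yields the Cramér–Rao bound, and summing over a basis yields a trace identity:

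$$\int\nabla^2W\,d\pi_W\succeq\frac{I}{v(\pi_W)},\qquad \int\operatorname{tr}\nabla^2W\,d\pi_W=\int\|\nabla W\|^2\,d\pi_W. \tag{6}$$

Let $\mathcal E$ be the event $\sum_i\|Y_i\|\le1$. By Markov's inequality it fails with probability at most $5\sigma\sqrt n\le\delta$. On $\mathcal E$ we have $\|Yc\|\le1$ for all $c\in[0,1]^5$, so $|G_0-F|\le1$. With Lemma 3.3, this gives on $\mathcal E$

$$\pi_{G_0}\le e^2\pi_F,\qquad \operatorname{Law}(p_s+Yc\mid Y)\le e^3\pi_F. \tag{7}$$

*Step 1: the averaged Hessian.* Define $H=2^{-k}\nabla^2G_k$ and $J=\int H\,d\pi_{G_k}$. Then

$$H(m)=2^{-k}\sum_s\nabla^2G_0(p_s)=2^{-k}\sum_s\int_{[0,1]^5}\nabla^2F(p_s+Yc)\,dc. \tag{8}$$

On $\mathcal E$, (7) gives $v(\pi_{G_0})\le8D^2$. Let $\mathcal E_1=\mathcal E\cap\{2^kv(\pi_{G_k})\le1/\lambda\}$. Lemma 3.3 and Markov's inequality give $\mathbb P(\mathcal E\setminus\mathcal E_1)\le\delta$. On $\mathcal E_1$ we have $J\succeq\lambda I$, by (6).

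The event $\mathcal E_1$ is determined before $m$ is drawn. We may therefore apply (F1) under $\pi_{G_k}$ to each entry of $H$:

$$\mathbb E\big[\mathbf 1_{\mathcal E_1}\|H(m)-J\|_{\mathrm{HS}}^2\big]\le\frac{C}{2^k\lambda}\,\mathbb E\big[\mathbf 1_{\mathcal E}\|\nabla H(m)\|_{\mathrm{HS}}^2\big].$$

By convexity, $\|\nabla H(m)\|_{\mathrm{HS}}^2\le2^{-k}\sum_s\|\nabla^3G_0(p_s)\|_{\mathrm{HS}}^2$. Lemma 3.3, (7) and Lemma 3.4 then bound the last expectation by $C\sigma^{-4}$, whatever the value of $k$. By our choice of $k$, the probability that $\mathcal E_1$ holds and $\|H(m)-J\|>\lambda/4$ is at most $\delta$. Thus, with probability at least $1-3\delta$, the event $\mathcal E$ holds and

$$H(m)\succeq\tfrac34\lambda I. \tag{9}$$

*Step 2: truncation.* Let

$$\Omega=\big\{u:\ \operatorname{tr}\nabla^2F(u)\le M\big(1+\langle\nabla^2F(u)Y_1,Y_1\rangle\big)\big\}.$$

Define $H_\Omega$ and $\widehat A_\Omega$ by replacing the matrix $\nabla^2F$ with $\mathbf 1_\Omega\nabla^2F$ in (8) and in (3)–(4), leaving $\varphi$ unchanged.

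For fixed $u$, the largest eigenvalue of $\nabla^2F(u)$ is at least $\operatorname{tr}\nabla^2F(u)/n$. So $u\notin\Omega$ forces the component of $Y_1$ along a corresponding eigenvector to be smaller than $\sqrt{n/M}$ in absolute value. Hence

$$\mathbb P(u\notin\Omega)\le\frac{\sqrt{n/M}}{\sigma}=\frac{\delta\lambda}{8e^3}.$$

Using (7), and then (6) for $F$,

$$\mathbb E\big[\mathbf 1_{\mathcal E}\operatorname{tr}(H(m)-H_\Omega)\big]\le e^3\int\mathbb P(u\notin\Omega)\operatorname{tr}\nabla^2F(u)\,d\pi_F(u)\le\frac{\delta\lambda}8 .$$

Since $H(m)-H_\Omega\succeq0$, we have $H_\Omega\succeq H(m)-\frac\lambda8I$ on $\mathcal E$, except with probability $\delta$.

*Step 3: quadrature.* The change of variable $\omega_1\mapsto t_*$ satisfies $dt_*/d\omega_1=(\varphi(1)-\varphi(0))/\varphi'(t_*)$. Therefore, over the choice of $(a,a')$, the matrices $\widehat A$ and $\widehat A_\Omega$ have means $H(m)$ and $H_\Omega$.

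For $i\ne j$, the point $\omega^{(i)}$ is uniform given $a'$, and $\omega^{(j)}-\omega^{(i)}=(j-i)a'$ is uniform modulo $1$. The nodes are thus pairwise independent. On $\mathcal E$ we have $\varphi(1)-\varphi(0)\le3$, so each truncated matrix $R_s(\omega)$ has trace, and hence Hilbert–Schmidt norm, at most $3M$. Chebyshev's inequality gives

$$\mathbb P\big(\mathcal E\text{ and }\|\widehat A_\Omega-H_\Omega\|>\lambda/8\big)\le\frac{9M^2}{N}\cdot\frac{64}{\lambda^2}\le\delta .$$

Combining this with (9) and Step 2, we get $\widehat A\succeq\widehat A_\Omega\succeq\frac\lambda2I$ with probability at least $1-5\delta$.

Finally, $G_0$ is $1$-Lipschitz, so Lemma 3.3 and (6) give $\mathbb E\operatorname{tr}\widehat A=\mathbb E\int\|\nabla G_0\|^2\,d\pi_{G_0}\le1$. Hence $\widehat A\preceq I/\delta$ except with probability $\delta$. ∎

## 4 From Preconditioning to Minimization

Building $\widehat A$ requires sampling, and sampling requires a preconditioner. We therefore follow a decreasing sequence of sublevel sets, and use the preconditioner of each set to build that of the next. From now on, "polynomial" means bounded by $(nL)^{O(1)}$.

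### 4.1 Sublevel Sets and Their Gauges

We may assume that $f$ is of class $C^3$. Indeed, convolution with a narrow smooth kernel preserves the bounds of Assumption 1 on $\frac32\mathsf B$ and changes $f$ by an arbitrarily small amount. The given oracle, called with one more bit, is then an oracle for the mollified function at all the precisions we use. We will reach accuracy $3\varepsilon/4$, which leaves room for this change.

Let $\eta$ be a power of two in $(\varepsilon/(4\Lambda),\varepsilon/(2\Lambda)]$, and define

$$g(x)=f(x)+4\Lambda\eta^{-4}\big(\|x\|^2-(1-\eta)^2\big)_+^4,\qquad g^\star=\min_{\mathsf B}g,\qquad K_\ell=\{x\in\mathsf B:g(x)\le\ell\}.$$

The function $g$ is convex and of class $C^3$. It satisfies $g\ge f$, with equality on $(1-\eta)\mathsf B$. Thus $g^\star\le\min_{\mathsf B}f+\varepsilon/2$, and it suffices to minimize $g$ within $\varepsilon/4$. On the unit sphere $g\ge3\Lambda$, so $K_\ell$ lies in the interior of $\mathsf B$ whenever $\ell\le2\Lambda$.

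In coordinates adapted to $K_\ell$, the function $g$ may be extremely steep. We apply Section 3 to a function of the gauge of $K_\ell$ instead. For $z$ in the interior of $K_\ell$, let

$$\gamma_{\ell,z}(x)=\inf\{t>0:\ z+(x-z)/t\in K_\ell\},\qquad F_{\ell,z}=\chi\circ\gamma_{\ell,z}.$$

Here $\chi(t)=\mathbb E(t-1-U_1-U_2-U_3)_+$, where the $U_i$ are independent and uniform on $[0,1]$. This piecewise polynomial is convex, non-decreasing, $1$-Lipschitz and of class $C^3$. It vanishes on $[0,1]$, is affine on $[4,\infty)$, and satisfies $t-5/2\le\chi(t)\le t$ for $t\ge0$.

We set $\theta=1/(13n)$ and let $\zeta$ be a power of two in $(\theta\varepsilon/80,\theta\varepsilon/40]$.

**Lemma 4.1.** *Let $\ell\le2\Lambda$ and $z\in\mathsf B$ have $O(L)$-bit entries and satisfy $\ell-g(z)\ge\theta\zeta/2$. Write $\gamma=\gamma_{\ell,z}$ and $F=F_{\ell,z}$. The following hold, uniformly in $\ell$ and $z$.*

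*(i) The set $K_\ell$ contains $z+r_0\mathsf B$, where $r_0=2^{-O(L)}$.*

*(ii) The function $F$ is convex and of class $C^3$, with bounded third derivative. Its gradient, its Hessian and the $\alpha$-Hölder constant of its Hessian are bounded by $2^{O(L)}$.*

*(iii) For $b=O(L)$ and $\|x\|\le2^{O(L)}$, the numbers $\gamma(x)$, $F(x)$ and each entry of $\nabla F(x)$ and $\nabla^2F(x)$ can be computed deterministically with error $2^{-b}$. This takes polynomial time, $O(nL)$ bits and oracle precision $O(L)$.*

The proof is given in Appendix C.

### 4.2 One Stage with Exact Sampling

We use the parameters (1) with $D=65n^2$ and $\delta=1/(120\tau)$, where

$$\tau=\big\lceil6\theta^{-1}\ln(3\Lambda/\zeta)\big\rceil=O(nL)$$

will bound the number of stages. In particular $k=O(\log(nL))$. We also set $P=2/\sqrt\lambda$ and $N_0=\lceil4(n+2)^4/\delta\rceil$.

For a positive definite matrix $A$, let $E_A=\{x:\langle Ax,x\rangle\le1\}$. A triple $(\ell,z,A)$ is called a *valid state* if $g^\star+\zeta\le\ell\le2\Lambda$ and

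$$z-\theta(K_\ell-z)\subset K_\ell,\qquad P^{-1}E_A\subset K_\ell-z\subset P\,E_A. \tag{10}$$

The state $(2\Lambda,0,I)$ is valid, since $\frac12\mathsf B\subset K_{2\Lambda}\subset\mathsf B$. Starting from a valid state, a *stage* consists of four steps.

1. Compute a multiple $d$ of $\zeta/2$ with $|d-(\ell-g(z))|\le\zeta$. If $d\le4\zeta$, stop and return $z$. Otherwise set $\ell^+=\ell-d/2$ and $K=K_{\ell^+}$.
2. Draw $N_0$ independent uniform points of $K$. Let $z^+$ be any point with $O(L)$-bit coordinates within distance $r_0/(4n+4)$ of their mean.
3. Draw $N_0$ further uniform points $X_j$ of $K$ and independent standard Gaussian numbers $\xi_{ij}$. Set
$$Y_i=\frac{\sigma}{3\sqrt{N_0}}\sum_{j=1}^{N_0}\xi_{ij}(X_j-z^+),\qquad i=1,\dots,5 .$$
4. Apply the construction of Section 3.1 to $F=F_{\ell^+,z^+}$ with this $Y$, which defines $\widehat A$.

For the analysis only, we introduce

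$$S=\frac1{N_0}\sum_j(X_j-z^+)(X_j-z^+)^\top,\qquad u=3S^{-1/2}(x-z^+).$$

**Proposition 4.2.** *Consider a stage started from a valid state.*

*(i) If it stops, then $g(z)\le g^\star+\varepsilon/4$.*

*(ii) Otherwise, $\ell^+-g(z)\ge\zeta$, $\ \ell^+-g^\star\le(1-\theta/6)(\ell-g^\star)$, and $z+\frac13(K_\ell-z)\subset K\subset K_\ell$.*

*(iii) In case (ii), the following holds with probability at least $1-8\delta$. In the coordinates $u$,*

$$\mathsf B\subset K\subset13n\,\mathsf B, \tag{11}$$

*and $(\ell^+,z^+,A^+)$ is valid for every symmetric $A^+$ with $\|A^+-\widehat A\|\le\lambda/16$ in the original coordinates.*

*Proof.* Let $x^\star$ minimize $g$ on $\mathsf B$. By (10), the point $x'=z-\theta(x^\star-z)$ belongs to $K_\ell$. Since $z=(x'+\theta x^\star)/(1+\theta)$, convexity gives

$$\Delta:=\ell-g(z)\ge\tfrac\theta2(\ell-g^\star). \tag{12}$$

If the stage stops, then $\Delta\le5\zeta\le\theta\varepsilon/8$, which proves (i). Otherwise $\Delta>3\zeta$, so $\frac23\Delta\le d\le\frac43\Delta$. Both $\ell-\ell^+$ and $\ell^+-g(z)$ are then at least $\Delta/3$. Together with (12) and convexity, this proves (ii).

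For (iii), first use coordinates in which $K$ has mean $0$ and covariance $I$. By (F2), $\mathsf B\subset K\subset(n+1)\mathsf B$. The mean in Step 2 has norm at most $1/4$, except with probability $16n/N_0\le\delta$. By Lemma 4.1(i) for $(\ell^+,z)$, the rounding error in Step 2 has norm at most $1/4$ in these coordinates. Hence $\|z^+\|\le1/2$ and

$$\tfrac12\mathsf B\subset K-z^+\subset(n+2)\mathsf B .$$

Given such a $z^+$, we have $I\preceq\mathbb ES\preceq\frac54I$ and $\mathbb E\|S-\mathbb ES\|_{\mathrm{HS}}^2\le(n+2)^4/N_0$. So $\frac12I\preceq S\preceq2I$, except with probability $\delta$. This implies (11), because $3/(2\sqrt2)\ge1$ and $3\sqrt2(n+2)\le13n$.

The first inclusion of (10) for $(\ell^+,z^+)$ follows from (11). As in (12), we deduce $\ell^+-g(z^+)\ge\theta\zeta/2$, so Lemma 4.1 applies to $F$.

Now condition on $z^+$ and the $X_j$, and use the coordinates $u$. The $Y_i$ are independent with law $\mathcal N(0,\sigma^2I)$. By (11), the gauge $\gamma=\gamma_{\ell^+,z^+}$ and the function $F$ are $1$-Lipschitz, and $\|u\|\le13n\,\gamma(u)$. Under $\pi_\gamma$, the variable $\gamma(u)$ has the Gamma law of shape $n$. The bounds on $\chi$ give $\pi_F\le e^{5/2}\pi_\gamma$. Therefore

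$$\int\|u\|^2\,d\pi_F\le e^{5/2}(13n)^2\,n(n+1)\le D^2,$$

and Assumption 2 holds. By Theorem 3.1 and Remark 3.2, we have $\frac\lambda2I\preceq\widehat A\preceq\frac1\delta I$ in these coordinates, except with probability $6\delta$.

The unit ball of the coordinates $u$ lies in $K-z^+$, hence in the original ball of radius $2$. A quadratic form of norm at most $\lambda/16$ in the original coordinates thus has norm at most $\lambda/4$ in the coordinates $u$. It follows that $\frac\lambda4I\preceq A^+\preceq\frac2\delta I$. With (11) and $13n\sqrt{2/\delta}\le P$, this gives the remaining inclusions of (10). ∎

**Remark 4.3.** The matrix $A$ does not appear in Steps 1–4. It will serve only to make the sampling fast. This is why the quality $P$ of the preconditioner is the same at every stage.

### 4.3 Implementation in Small Memory

We represent the new state by a *record*. It contains $\ell^+$, $z^+$, and approximations of $Y,y_1,\dots,y_k,m,a,a'$ with $O(L)$ bits per entry. Its size is $O(knL)=O(nL\log(nL))$ bits. The matrix $A^+$ is never stored: it is defined entry by entry as the output of a deterministic routine that evaluates (4) from the record. The initial matrix $I$ needs no record.

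**Proposition 4.4.** *Given a valid state represented in this way, a stage can be run in polynomial time with $O(nL\log(nL))$ bits. If it does not stop, it produces the record of a valid state with probability at least $1-12\delta$.*

*Proof.* We describe how a record is read and how the samples are drawn, and then account for errors and resources.

*Reading a record.* Consider (3) for $q$ and $Y_1$ of norm at most $2^{O(L)}$. By Lemma 4.1(ii) and $\varphi'\ge1$, the number $t_*$ is a $2^{O(L)}$-Lipschitz function of $(q,Y_1,\omega_1)$. Hence $R_s(\omega)$ is $\alpha$-Hölder in these variables, with constant $2^{O(L)}$.

By Lemma 4.1(iii), we can compute $t_*$ by bisection, and then any entry of $R_s(\omega)$, with error $2^{-b}$ for any $b=O(L)$. Inexact comparisons in the bisection are harmless because $\varphi'\ge1$. The $2^kN$ terms of (4) are added one at a time.

Suppose that the record holds its variables with error $2^{-b}$. The computed nodes then have error at most $2N2^{-b}$ in each coordinate, unless a coordinate of some exact node is this close to $0$ or $1$. That exception has probability at most $20N^22^{-b}$. For a large enough $b=O(L)$, this probability is below $\delta/2$, and otherwise the routine returns each entry of $\widehat A$ with error at most $\lambda/(16n)$.

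We compute the entries $(i,j)$ and $(j,i)$ by the same call. Since the oracle repeats its answers, the routine defines one fixed symmetric matrix $A^+$. Its entries have $O(L)$ bits, and $\|A^+-\widehat A\|\le\lambda/16$. The routine uses polynomial time and $O(nL)$ bits of workspace, and it never refers to an earlier record.

*Sampling.* Apply Lemma 2.5 to the current matrix $A$, and use the coordinates $w$ given by $x=z+Tw$. The entries of $T$ are recomputed whenever they are needed. By (10) and Proposition 4.2(ii), we have $\|T\|\le2P$, and in these coordinates

$$(3P)^{-1}\mathsf B\subset K\subset P\,\mathsf B. \tag{13}$$

Every draw is made with Lemma 2.4 and tolerance $\delta'=\delta/(4N_0+2k+1)$.

In Steps 2 and 3 we use the potential $W=\beta(\gamma_{\ell^+,z}-1)_+$ with $\beta=n+n/\delta'$. By (13), it satisfies the hypotheses of Lemma 2.4 with a polynomial $Q$. Its density is constant on $K$, and

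$$\pi_W(\mathbb R^n\setminus K)\le\int_0^\infty n(1+t)^{n-1}e^{-\beta t}\,dt\le\frac n{\beta-n}=\delta'.$$

Each such draw is thus within $2\delta'$ of the uniform law. Only running sums of the sampled points are kept.

In Step 4 we sample from $\pi_{G_i}$ for $0\le i\le k$. Suppose that (11) holds and that, in the coordinates $u$,

$$\sum_{j=1}^5\|Y_j\|\le1,\qquad \|y_j\|\le3kD/\delta\quad\text{for all }j\le i. \tag{14}$$

Applying (11) and (13) to $K-K$ shows that the norms of the coordinates $u$ and $w$ are equivalent up to a polynomial factor. Both origins lie in $K$. The function $G_i$ equals $2^i$ times an average of translates of $F$ by vectors of polynomial length. Moreover $F$ is $1$-Lipschitz and $F(u)\ge\|u\|/(13n)-5/2$. Hence $G_i$ satisfies the hypotheses of Lemma 2.4 in the coordinates $w$, with a polynomial $Q$ fixed in advance.

To evaluate $G_i$ with inverse polynomial error, we enumerate its $2^i$ terms and replace each integral over $[0,1]^5$ by a Riemann sum. Polynomially many nodes suffice, because the integrand is $1$-Lipschitz in $c$ by (14).

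*Errors.* In the exact stage, given (11), the bounds (14) hold for all $i\le k$ except with probability $2\delta$. Indeed, the first bound is the event $\mathcal E$. Each $y_j$ is half the difference of two points $p_s$, so Lemma 3.3 and (7) give $\mathbb E[\mathbf 1_{\mathcal E}\|y_j\|]\le3D$, and Markov's inequality applies.

The program draws $O(L)$ bits for each coordinate of a point in a grid cube and for each coordinate of $a$ and $a'$. It obtains the $\xi_{ij}$ from such uniform numbers by the Box–Muller formula. For the analysis, extend all these uniform numbers by infinitely many random bits, and define real variables $X_j,Y,y_i,m,a,a'$ by the exact formulas.

The program holds these real variables with error at most $2^{-b}$, for any chosen $b=O(L)$. The only exception is when a Box–Muller input is exponentially small, which has probability below $\delta/2$. As long as (11) and (14) hold, the program therefore evaluates the potentials defined by the real variables within the error allowed by Lemma 2.4.

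Given the past, each real draw is then within $2\delta'$ of its exact law in Steps 2 and 3, and within $\delta'$ in Step 4. These distances add up to $\delta$. Coupling the draws one after another, the real variables coincide with those of an exact stage, unless that stage violates (11) or (14), or an event of probability at most $\delta$ occurs.

The total failure probability is at most $12\delta$. It consists of $8\delta$ from Proposition 4.2, $2\delta$ from (14), $\delta$ from the coupling, and $\delta$ from the two rounding exceptions.

*Resources.* The sampler calls the routine for $T$, which calls the routine for $A$, which calls Lemma 4.1(iii), which calls the oracle. The potentials are evaluated directly by Lemma 4.1(iii). This nesting has constant depth, and each level uses polynomially many calls and $O(nL)$ bits. Beyond this workspace we keep only the old and the new record, and the old one is erased at the end of the stage. All precisions can be chosen independently of the stage, because the bounds of Lemma 4.1 are uniform. ∎

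*Proof of Theorem 2.1.* Start from $(2\Lambda,0,I)$ and run stages until one of them stops. Initially $\ell-g^\star\le3\Lambda$. While the states are valid, Proposition 4.2(ii) shows that each stage that does not stop multiplies this gap by at most $1-\theta/6$ and leaves it at least $\zeta$. There are thus at most $\tau$ such stages.

By Proposition 4.4, they all succeed with probability at least $1-12\delta\tau=9/10$. The point returned then satisfies $g(z)\le g^\star+\varepsilon/4$, which suffices by Section 4.1. To obtain the resource bounds on every run, the program returns $0$ as soon as a preset time, memory or precision limit would be exceeded. ∎

## 5 Conclusions and Perspectives

For smooth convex functions, polylogarithmic dependence on the accuracy and the conditioning is compatible with nearly linear memory. The oracle already contains the curvature information, and logarithmically many vectors suffice to record where to read it. In the sense of polynomial-time complexity, the combination of first- and second-order properties sought in [9] is therefore attainable.

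The main open case is that of general non-smooth functions. Mollifying such a function gives one that satisfies the regularity part of Assumption 1, with $\Lambda$ polynomial in $n/\varepsilon$. Monte Carlo integration, however, evaluates it only with inverse polynomial error, whereas Lemma 4.1(iii) needs $O(L)$ correct bits. We also do not know whether randomness can be avoided, or whether a constant number of vectors suffices. Finally, it would be valuable to replace the random walk and the exact linear algebra by an inertial scheme with a moderate running time.

# Appendices

## A Sampling in Small Memory

*Proof of Lemma 2.4.* We follow [2]. On $Q^{-1}\mathsf B$ we have $e^{-W}\ge e^{-W(0)-1}$. The growth condition then gives

$$\pi_W\big(\mathbb R^n\setminus[-r,r]^n\big)\le e^{Q+1}\,n!\,(2Q^2)^n\,e^{-r/(2Q)} .$$

This is at most $\delta/4$ for an integer $r$ of polynomial size. Divide $[-r,r]^n$ into cubes of side $h$, the largest power of two below $\delta/(20Qn)$. Replacing $W$ on each cube by its value at the center changes the normalized density by a factor between $e^{-Qh\sqrt n}$ and $e^{Qh\sqrt n}$. This costs at most $\delta/4$ in total variation.

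Run the lazy Metropolis walk on the centers, with weights $e^{-W}$, proposing each neighbor with probability $1/(4n)$. Let $\pi$ be $\pi_W$ conditioned on $[-r,r]^n$. The stationary flow between two adjacent cubes is at least $h/(Cn)$ times the $\pi$-surface measure of their common face. Since $v(\pi)\le nr^2$, (F1) shows that the conductance is at least $\Phi=h/(Crn^{3/2})$.

If $\pi_{\min}$ is the smallest stationary probability, then $\log(1/\pi_{\min})$ is polynomial. By [22], the walk is within $\delta/4$ of stationarity after $t=O(\Phi^{-2}\log(4/(\delta\pi_{\min})))$ steps, from any starting cube. An error of at most $\delta/(4t)$ in each acceptance probability changes the final law by at most $\delta/4$. The walk stores only its position, one proposal and a counter. ∎

## B Linear Algebra in Small Memory

*Proof of Lemma 2.5.* We first compute determinants exactly. Let $B$ be a square integer matrix of order at most $n$, with $O(b)$-bit entries. For a prime $p>n$, the traces of $B,B^2,\dots,B^n$ modulo $p$ are obtained by applying $B$ repeatedly to each basis vector. This stores $O(n)$ residues. Newton's identities then give $\det B$ modulo $p$.

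By Hadamard's inequality, $\det B$ has $O(nb)$ bits. It is therefore determined by its residues modulo $O(nb)$ primes of $O(\log(nb))$ bits each. We combine these residues one at a time by the Chinese remainder theorem, and stop once the product of the primes exceeds twice Hadamard's bound. This takes polynomial time and $O(nb)$ bits. After scaling by a power of two, it applies to every minor of $A$.

Let $A_j$ be the leading $j\times j$ submatrix of $A$, and let $t_j$ be $A_j^{-1}e_j$ padded with zeros. Then $\langle At_j,t_i\rangle=0$ for $i<j$, and $\langle At_j,t_j\rangle=(t_j)_j>0$. The matrix $T$ with columns $t_j/\sqrt{(t_j)_j}$ thus satisfies $T^\top AT=I$.

By Cramer's rule, each non-zero entry of column $j$ is a signed minor of $A_j$ divided by $\sqrt{\det A_j\det A_{j-1}}$, with $\det A_0=1$. One integer division and one integer square root on $O(nb)$-bit numbers give the required approximation. ∎

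## C Regularity and Evaluation of the Gauge

*Proof of Lemma 4.1.* On $\mathsf B$, the gradient of $g$, its Hessian and the Hölder constant of its Hessian are bounded by $2^{O(L)}$. We have $g=\ell$ on $\partial K_\ell$ and $\ell-g(z)\ge2^{-O(L)}$. This proves (i), and shows that $\gamma$ is $2^{O(L)}$-Lipschitz.

For $x\ne z$, let $\bar x=z+(x-z)/\gamma(x)\in\partial K_\ell$. By convexity,

$$\kappa(x):=\langle\nabla g(\bar x),\bar x-z\rangle\ge\ell-g(z)\ge2^{-O(L)} .$$

The implicit function theorem shows that $\gamma$ is of class $C^3$ away from $z$, with

$$\nabla\gamma(x)=\frac{\nabla g(\bar x)}{\kappa(x)},\qquad \nabla^2\gamma(x)=\frac{\Pi^\top\nabla^2g(\bar x)\,\Pi}{\gamma(x)\,\kappa(x)},\qquad \Pi=I-(\bar x-z)\nabla\gamma(x)^\top .$$

On $\{\gamma\ge1\}$, the maps $\bar x$, $1/\gamma$, $1/\kappa$ and $\nabla g(\bar x)$ are bounded and Lipschitz, with constants $2^{O(L)}$. The map $\nabla^2g(\bar x)$ is bounded and $\alpha$-Hölder, with constants of the same order. Now

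$$\nabla F=\chi'(\gamma)\nabla\gamma,\qquad \nabla^2F=\chi''(\gamma)\nabla\gamma\nabla\gamma^\top+\chi'(\gamma)\nabla^2\gamma,$$

and both vanish on $\{\gamma\le1\}$. This gives the quantitative bounds in (ii). The third derivative of $\gamma$ is bounded on $\{\gamma\ge1\}$ by compactness and homogeneity, so that of $F$ is bounded. Finally, $F$ is convex because $\gamma$ is convex and $\chi$ is convex and non-decreasing.

For (iii), we compute $\gamma(x)$ by bisection on $t\in(0,2^{O(L)}]$, testing whether $x_t=z+(x-z)/t$ lies in $K_\ell$. Points outside $\mathsf B$ are rejected without a query. For $x_t\in\mathsf B$, convexity of $g$ along the ray from $z$ gives

$$|g(x_t)-\ell|\ge(\ell-g(z))\,\Big|\frac{\gamma(x)}t-1\Big| .$$

If $x_t$ and $g(x_t)$ are computed with error $2^{-b'}$, a test can thus be wrong only when $|t-\gamma(x)|\le2^{O(L)-b'}$. This yields $\gamma(x)$, and hence $F(x)$, to any precision $O(L)$.

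By (ii), first- and second-order finite differences of $F$ with step $h\le1$ approximate the corresponding derivatives within $2^{O(L)}h^\alpha$. It remains to take $h=2^{-O(L)}$ small enough, and to evaluate $F$ with error at most $2^{-b}h^2/8$. ∎
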